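\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MUR}{MU_{\RR}}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Be}{Be}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\MR}{MR}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
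\newtheorem{prop}[equation]{Proposition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exm}[equation]{Example}

\title[Real algebraic approximation from $C_2$-equivariant homotopy]{Real algebraic approximation from $C_2$-equivariant stable homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which continuous maps from the real points of a smooth projective variety to those of a smooth projective rational variety are uniform limits of regular maps. The only obstruction is stable: the class of the map in Real cobordism must come from real motivic homotopy theory by $C_2$-Betti realization. We evaluate this obstruction for rational surfaces and for flag varieties. In particular, every map from a sphere, or from a real, complex or quaternionic projective space, to a real flag manifold is a limit of regular maps.
\end{abstract}

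\maketitle

\tableofcontents

\section{Introduction}

Let $X$ and $W$ be connected smooth projective varieties over $\RR$, of dimensions $n$ and $p$. Let $K\subseteq X(\RR)$ be a nonempty compact semialgebraic set; the main case is $K=X(\RR)$. A continuous map
$$ f\colon K\to W(\RR) $$
is \emph{regular} if it is the restriction of a rational map $X\dashrightarrow W$ defined at every point of $K$. It is \emph{approximable} if it is a uniform limit of regular maps. The variety $W$ is \emph{retract rational} if some dense open subset of $W$ is a retract, over $\RR$, of an open subset of an affine space. Varieties that are rational over $\RR$ are retract rational.

\subsection*{Betti realization and regular maps}

Complex points with their conjugation action define a functor
$$ \Be^{C_2}\colon \SH(\RR)\to \mathrm{Sp}^{C_2} $$
from real motivic spectra to genuine $C_2$-spectra. Bachmann \cite{Ba} showed that its composite with geometric fixed points is the localization that inverts $\rho$. Behrens and Shah \cite{BS} showed that, after completion at a prime, $\Be^{C_2}$ is itself a localization of the cellular category. Stably, then, all of topology is reached from real algebraic geometry by inverting maps.

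One would also like to know which maps are reached when nothing is inverted, completed or stabilized. This is the classical problem of deciding which $f$ are approximable \cite[Ch.~13]{BCR}. The Weierstrass theorem does not extend to this setting: every regular map $S^1\times S^1\to S^2$ is null homotopic. When $W$ is a Grassmannian there is a complete answer, namely that $f$ is approximable if and only if the vector bundle it classifies is algebraic.

\emph{We show that, for every retract rational target, the answer is read off from the stable functor $\Be^{C_2}$.}

\subsection*{Statement of results}

The realization of the algebraic cobordism spectrum $\MGL$ is the Real cobordism spectrum $\MUR$. For a $C_2$-space $B$ we put
$$ \MR(B;W):=[B_+,\MUR\wedge W(\CC)_+]^{C_2}. $$
Give $K$ the trivial action. A map $f\colon K\to W(\RR)$ is then an equivariant map to $W(\CC)$, and has a class $[f]\in\MR(K;W)$. An element of this group is \emph{algebraic} if it lies in the image of
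\begin{equation}\label{eq:real}
[X_+,\MGL\wedge W_+]_{\RR}\xrightarrow{\Be^{C_2}}\MR(X(\CC);W)\longrightarrow\MR(K;W).
\end{equation}
Here is the main result.

\begin{thm}[see Thm.~\ref{thm:main}]\label{thm:A}
Suppose that $W$ is retract rational. A continuous map $f\colon K\to W(\RR)$ is approximable if and only if $[f]$ is algebraic.
\end{thm}

There is no hypothesis on $X$, on the dimensions, or on the fundamental group of $W(\RR)$. So the unstable homotopy type of $f$ plays no role.

\begin{cor}
Suppose that $W$ is retract rational. If $f$ is approximable and $\Sigma^\infty_+f\simeq\Sigma^\infty_+f'$, then $f'$ is approximable.
\end{cor}

The criterion can be evaluated in practice. Write $H^1_{\mathrm{alg}}(K;\FF_2)$ for the group of first Stiefel--Whitney classes on $K$ of algebraic line bundles on $X$.

\begin{thm}[see Thm.~\ref{thm:tate} and Ex.~\ref{ex:surfaces}]
Let $W$ be a rational surface over $\RR$ with $W(\RR)$ nonorientable. Then $f$ is approximable if and only if
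$$ f^*H^1(W(\RR);\FF_2)\subseteq H^1_{\mathrm{alg}}(K;\FF_2). $$
\end{thm}

A \emph{flag variety} is a projective homogeneous variety of a semisimple group over $\RR$. If its real locus is nonempty, we call that locus a \emph{real flag manifold}. For these the criterion is purely topological.

\begin{thm}[see Thm.~\ref{thm:oka}]
Let $X$ and $W$ be flag varieties with real points. Then $f$ is approximable if and only if $[f]$ extends to $\MR(X(\CC);W)$. In particular, the restriction to real points of any continuous equivariant map $X(\CC)\to W(\CC)$ is approximable.
\end{thm}

\begin{thm}[see Thm.~\ref{thm:rankone}]\label{thm:D}
Every continuous map from $S^n$, $\RR P^n$, $\CC P^n$ or $\HH P^n$ to a real flag manifold is approximable.
\end{thm}

Besides spheres and Grassmannians, the real flag manifolds include the Stiefel manifolds over $\RR$, $\CC$ and $\HH$, the groups $SO(m)$, $U(m)$ and $Sp(m)$, and the adjoint orbits of all compact connected Lie groups. Bochnak and Kucharz conjectured that regular maps are dense in $C^\infty(S^n,Y)$ for every homogeneous space $Y$ of a linear real algebraic group \cite[Conj.~I]{BK2}. Together with \cite[Thm.~1.1]{BK2}, Theorem~\ref{thm:D} proves this for all real flag manifolds $Y$. We do not settle the conjecture for the remaining homogeneous spaces, which need not be retract rational.

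\subsection*{Relationship to earlier work}

A map that is homotopic to a regular map is known to be approximable when the target is homogeneous, by Bochnak and Kucharz \cite{BK2}, and when it is retract rational, by Banecki \cite{Ban2,Ban3}. These theorems leave open which homotopy classes contain a regular map, and Theorem~\ref{thm:A} answers that question. As far as we know, an answer for arbitrary $X$ was available only for targets such as Grassmannians, where maps are described by vector bundles and their sections. For curves $X$ see \cite{BK1,BW}. For maps from spheres to orthogonal and unitary groups see \cite{Ban1}, and for obstructions derived from the complexification see \cite{Ban4}. The use of cobordism to obstruct algebraicity goes back to Totaro \cite{To}.

Our proof applies Banecki's theorem to a Hilbert scheme of points on $W\times\AF^r$ instead of to $W$. It was suggested by the theorem of Elmanto, Hoyois, Khan, Sosnilo and Yakerson that $\Omega^\infty\MGL$ is the motivic group completion of the moduli of finite syntomic schemes \cite{EHKSY}. We do not use that theorem. We prove the topological statement we need by scanning, in the manner of Segal \cite{Se2}. Two other steps adapt known arguments. Proposition~\ref{prop:moving} iterates a blow-up construction of Koll\'ar and Voisin \cite[\S3]{KV}. Proposition~\ref{prop:descent} is a global version of a local argument of Banecki \cite[\S2]{Ban3}.

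\subsection*{Organization of the paper}

Sections~\ref{sec:covers} and~\ref{sec:PT} are topological. They introduce families of finite schemes over $W$, which we call covers, and show that Real cobordism determines a cover up to homotopy and the addition of a constant.

Section~\ref{sec:background} collects the facts we use about algebraic and Real cobordism.

Section~\ref{sec:regular} represents algebraic classes by regular covers.

Section~\ref{sec:main} removes the added constant and proves the main theorem.

Section~\ref{sec:examples} treats the examples.

\section{Finite syntomic covers}\label{sec:covers}

\subsection*{The space of covers}

Let $H_{N,r}$ be the open subscheme of the Hilbert scheme of $W\times\AF^r$ that parametrizes local complete intersection (lci) subschemes of finite length $N$. Such subschemes have unobstructed deformations, and a general perturbation of their equations makes them reduced. Hence $H_{N,r}$ is smooth, and the reduced subschemes are dense in it. Put
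$$ \cM:=\coprod_{N\ge0}\ \bigcup_r H_{N,r}(\RR). $$

\begin{dfn}
A \emph{cover} of a finite complex $B$ is a continuous map $Z\colon B\to\cM$.
\end{dfn}

A cover gives a vector bundle of real algebras $\cO(Z_b)$ with lci fibers, and a continuous family of morphisms $Z_b\to W$. Conversely, such data come from a cover, since $r$ sections that span the bundle embed the $Z_b$ in $\AF^r$. Two embeddings $\iota_0,\iota_1$ are joined by the embeddings $((1-t)\iota_0,t\iota_1)$. The homotopy class of a cover is therefore independent of the embedding, and the disjoint union $Z\sqcup Z'$ is defined up to homotopy. A map $B\to W(\RR)$ is a cover of degree one.

A cover of $K$ is \emph{regular} if it comes from a finite flat morphism $Y\to U$ with lci fibers and a morphism $Y\to W$, where $U\subseteq X$ is a Zariski neighborhood of $K$. We may always take $U$ affine, by removing a hypersurface defined by a sum of squares. Up to the choice of embedding, regular covers are thus the same as regular maps $K\to H_{N,r}(\RR)$.

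\subsection*{Group completion}

For a finite set $S$, let $\cA(S_+)$ be the space of $S$-tuples of pairwise disjoint finite lci subschemes of $W_\CC\times\AF^\infty_\CC$. Unions and complex conjugation make $\cA$ a $\Gamma$-$C_2$-space, with $\cA(S^0)^{C_2}=\cM$. Its prolongation $\cA(T)$ to a pointed $C_2$-space $T$ consists of finite sums $\sum[Z_i;t_i]$ of disjoint subschemes with labels $t_i\in T$. Terms with equal labels are merged, and terms labeled by the base point are dropped.

Let $V=\CC^r$, $r\geq1$, with the conjugation action. The \emph{suspension} of a cover $Z$ is the equivariant map
$$ B_+\wedge S^V\to\cA(S^V),\qquad (b,v)\mapsto[Z_b;v]. $$

\begin{prop}\label{prop:gp}
If the suspensions of two covers $Z,Z'$ of $B$ are equivariantly homotopic, then $Z\sqcup c\simeq Z'\sqcup c$ for some constant cover $c$.
\end{prop}

\begin{proof}
We first check that $\cA$ is special. This means that $\cA(S_+)\subseteq\cA(S^0)^S$ is an equivariant equivalence for every finite $C_2$-set $S$. Choose an equivariant injection $\epsilon\colon S\to\CC$. Let $j_t$ shift the coordinates of $\AF^\infty$ by one place, and give the $s$-th subscheme the first coordinate $t\epsilon(s)$. Each $j_t$ preserves $\cA(S_+)$, the map $j_1$ lands in it, and $j_0$ is homotopic to the identity through linear injections. This gives the equivalence.

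The $\Gamma$-space $\cA$ is also cofibrant. Indeed, $\cA(S_+)$ is a union of manifolds along closed $(\Sigma_S\times C_2)$-equivariant embeddings, and its degenerate part is a union of components. The theorem of Segal and Shimakawa (\cite{Se1,Sh}, \cite[App.~B]{Sch}) now says that
$$ \cM\to(\Omega^V\cA(S^V))^{C_2} $$
is a group completion of the $E_\infty$-space $\cM$.

Every component of $\cM$ contains a reduced subscheme, so $\pi_0\cM$ is finitely generated. Let $x\in\cM$ be the sum of a set of generators. It suffices to show that the group completion $\cM[x^{-1}]$ is the telescope of $-\sqcup x\colon\cM\to\cM$, because $B$ is finite. This holds if the cyclic permutation of $x\sqcup x\sqcup x$ is a null homotopic loop in $\cM$ \cite[\S5]{BEHKSY}.

That loop is the cover of $S^1$ given by the product of $x$ with the connected triple covering. The real subschemes of length three of $\PP^1$ are lci and form an $\RR P^3$. Rotating three equally spaced points of the circle $\PP^1(\RR)$ through a third of a turn gives a loop in this $\RR P^3$. Its square is null homotopic, and classifies the connected triple covering. Taking the product with $x$ gives the required null homotopy.
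\end{proof}

\subsection*{General position}

\begin{lem}\label{lem:gen}
Let $E$ be a vector bundle of rank $m$ on a complex variety $P$ of dimension at most $m$. Let $\Gamma$ be a finite-dimensional affine space of sections that surjects onto $E_{t_1}\oplus\dots\oplus E_{t_\ell}$ for all distinct points $t_1,\dots,t_\ell$. Then the sections with infinitely many zeros form a constructible subset of $\Gamma$ of codimension at least $\ell$.
\end{lem}

\begin{proof}
The variety of tuples $(s,t_1,\dots,t_\ell)$, where the $t_i$ are distinct zeros of $s$, has dimension at most $\dim\Gamma$. Its fiber over a section with infinitely many zeros has dimension at least $\ell$.
\end{proof}

\section{The Pontryagin--Thom class of a cover}\label{sec:PT}

Let $\gamma$ be the total space of the tautological bundle on $\Gr_r(\CC^M)$, with its Hermitian metric. Let $D_t\subset V=\CC^r$ be the open ball of radius $t$.

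\subsection*{Presentations}

\begin{dfn}
A \emph{presentation} over $B$ consists of an invariant open set $O\subseteq B\times V$ and a continuous equivariant map
$$ F=(s,\phi)\colon O\to\gamma\times W(\CC), $$
holomorphic in the variable in $V$, whose zero set $\{s=0\}$ is compact.
\end{dfn}

The zero scheme $Z_b$ of $s(b,-)$ is a compact analytic subspace of $V$. It is therefore finite, and it is lci. We embed it in $W\times V$ by $z\mapsto(\phi(b,z),z)$.

The part of $Z_b$ inside a small ball, with no zeros on its boundary, varies continuously in the Hilbert scheme. Indeed, its length is a mapping degree, so it is locally constant. Its ideal is the radical of the Grothendieck residue pairing \cite[Ch.~5]{GH}, which is given by an integral that is continuous in $b$. So a presentation defines a cover $Z$.

Choose a finite $C_2$-subcomplex $N\subset O$ that contains the zero set in its interior. Let $\partial N$ be its frontier, and choose $\delta>0$ with $|s|>\delta$ on $\partial N$. The map $(s/\max(|s|,\delta),\phi)$ gives
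$$ t_F\colon B_+\wedge S^V\to N/\partial N\to D(\gamma)/S(\gamma)\wedge W(\CC)_+, $$
and hence a class $[F]\in\MR(B;W)$. Replacing $s$ by $s\oplus\mathrm{id}$ on $O\times\CC$ suspends $t_F$ and does not change $Z$. After shrinking and translating their domains, two presentations have a disjoint union, whose class is the sum of their classes.

\begin{exm}\label{ex:pres}
(1) A map $f\colon B\to W(\RR)$ has the presentation $s(b,v)=v$, $\phi(b,v)=f(b)$. Its class is $[f]$.

(2) Let $Y$ be smooth of pure dimension $n$, with a finite morphism to $X$ and a morphism to $W$. Then $Y\to X$ is flat with lci fibers, so $Y$ defines a regular cover of $K$. Over an affine $U\supseteq K$, embed $Y_U$ in $U\times\AF^r$ with normal bundle $\nu$. Since $Y_U$ is smooth and affine, it has an affine \'etale neighborhood with a retraction $\pi$ onto $Y_U$. On this neighborhood there is a section $s$ of $\pi^*\nu$ that vanishes on $Y_U$ and induces the identity of $\nu$. Embed $\nu$ in a trivial bundle, and restrict to a small Euclidean neighborhood of the part of $Y(\CC)$ over $K$. This gives a presentation of the cover. Its class is the restriction to $K$ of the composite
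$$ X(\CC)_+\to\MUR\wedge Y(\CC)_+\to\MUR\wedge W(\CC)_+, $$
where the first map is the Gysin map.
\end{exm}

\subsection*{Local families}

Let $L$ be a finite $C_2$-complex. A \emph{local family} on $L$ is a map $F=(s,\phi)$ as above, defined on an invariant open subset of $L\times D_3$. In place of compactness, we require its zero set to be closed in $L\times D_3$ and to have discrete fibers over $L$. We now attach to it an equivariant map $L\to\cA(S^V)$.

Let $\Sigma\subset L\times V$ be a compact invariant set with finite fibers over $L$. A \emph{rounding} of $\Sigma$ is an equivariant map $\lambda\colon\Sigma\to V$ such that $|\lambda(k,z)-z|<1/2$, and such that near each point of $\Sigma$ it is a continuous function of $k$ alone.

Roundings exist. Surround the points of the fiber over $k_0$ by small disjoint balls. Nearby fibers lie in these balls, and we send each of their points to the center of its ball. We then patch by a partition of unity on $L$ and average over $C_2$. Roundings form a convex set, and they pull back along equivariant maps $L'\to L$.

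Fix a radial collapse $\kappa\colon V\to S^V$ that sends the complement of $D_1$ to the base point. Given a local family, let $\Sigma$ be the part of its zero set with $|z|\le2$, and choose a rounding $\lambda$. Write $Z_{k,z}\subset W\times V$ for the component at $z$ of the zero scheme over $k$. Define
\begin{equation}\label{eq:scan}
L\to\cA(S^V),\qquad k\mapsto\sum_{z\in\Sigma_k}[Z_{k,z};\kappa\lambda(k,z)].
\end{equation}

This map is continuous at each $k_0$. Near a zero over $k_0$ with $|z|<2$, the zeros over $k$ form a continuously varying subscheme with a single, continuously varying label. Near a zero with $|z|=2$, all labels are the base point.

The map sends every $k$ over which there are no zeros to the base point. Up to homotopy relative to such points it does not depend on $\lambda$. A local family on $L\times[0,1]$ gives a homotopy.

\subsection*{Thickenings}

Let $(L,L_0)$ be a finite $C_2$-pair, and let $(s,\phi)\colon L\to\gamma\times W(\CC)$ be a continuous equivariant map with $s\neq0$ on $L_0$. Let $E_k$ be the fiber of $\gamma$ containing $s(k)$. A \emph{thickening} of $(s,\phi)$ is a continuous equivariant family of holomorphic maps $\sigma_k\colon D_5\to E_k$ such that:
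\begin{enumerate}
\item the zeros of $\sigma_k$ in $\overline D_3$ are isolated;
\item $\operatorname{Re}\langle\sigma_k(z),s(k)\rangle>0$ for $k\in L_0$ and $z\in\overline D_3$.
\end{enumerate}
Then $(\sigma_k(z),\phi(k))$ is a local family, and \eqref{eq:scan} gives a map $L/L_0\to\cA(S^V)$.

\begin{lem}\label{lem:thick}
Thickenings exist, and the equivariant homotopy class of $L/L_0\to\cA(S^V)$ does not depend on the thickening.
\end{lem}

\begin{proof}
Both conditions are open for uniform convergence on $L\times\overline D_4$. For (1), surround the zeros by small spheres on which $\sigma_k$ does not vanish. The zeros in $\overline D_3$ of a nearby map lie inside these spheres, where its zero set is compact and hence finite.

Any family satisfying (2) is a limit of thickenings. To see this, truncate its Taylor series at a large degree $d\ge\dim L$. By Lemma~\ref{lem:gen}, the polynomial maps $\CC^r\to\CC^r$ of degree at most $d$ with infinitely many zeros lie in an algebraic set of codimension at least $d+1$. This set is $GL_r$-invariant and defined over $\RR$. We can therefore perturb the family off it, first over the fixed cells of $L$ using real polynomials, and then over the free cells.

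Applying this to $\sigma_k=s(k)$ proves existence. Given two thickenings, apply it to the linear homotopy between them, on $L\times[0,1]$. By openness, the ends of the perturbed homotopy are joined linearly to the given thickenings through thickenings.
\end{proof}

For the pair $(D(\gamma)\times W(\CC),S(\gamma)\times W(\CC))$ we obtain a map
$$ \theta\colon D(\gamma)/S(\gamma)\wedge W(\CC)_+\to\cA(S^V). $$

\subsection*{The comparison theorem}

\begin{thm}\label{thm:top}
Let $F,F'$ be presentations of covers $Z,Z'$ of $B$. If $[F]=[F']$, then $Z\sqcup c\simeq Z'\sqcup c$ for some constant cover $c$.
\end{thm}

\begin{proof}
After increasing $r$ and $M$, the maps $t_F$ and $t_{F'}$ are equivariantly homotopic. By Proposition~\ref{prop:gp}, it suffices to show that $\theta\circ t_F$ is the suspension of $Z$, up to a self-equivalence of $S^V$ that does not depend on $F$.

For $0<t\le1$ and $R$ large, consider the local family
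$$ F^t((b,v),z)=F(b,v+tz) $$
on $B\times\overline D_R$. It has no zeros over $|v|=R$. So it defines maps $g_t\colon B_+\wedge S^V\to\cA(S^V)$, and these are all homotopic.

Take $t=1$. A rounding $\lambda$ of the zero set of $F$ gives the rounding $\lambda(b,v+z)-v$ for $F^1$. With this choice, $g_1$ is the value at $t'=1$ of the homotopy
$$ (b,v)\mapsto\sum_{y\in Z_b}[Z_{b,y}-t'v;\ \kappa(t'\lambda(b,y)-v)],\qquad 0\le t'\le1. $$
Its value at $t'=0$ is $[Z_b;\kappa(-v)]$. This is the suspension of $Z$ composed with a self-equivalence of $S^V$.

Now take $t$ small. Then $F^t$ has zeros only over the interior of $N$, so $g_t$ factors through $N/\partial N$. For $k=(b,v)\in N$, let $\sigma_k(z)$ be the orthogonal projection of $s(b,v+tz)\in\CC^M$ to $E_k$. This is a thickening of $F|_N$ relative to $\partial N$, and it has the same zero schemes as $F^t$. Deform $\phi(b,v+tz)$ to $\phi(b,v)$ by scaling $z$. We see that $g_t$ is homotopic to the map given by the thickening $\sigma$.

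The composite $\theta\circ t_F$ is given by another thickening of $F|_N$, the one pulled back from $D(\gamma)\times W(\CC)$. By Lemma~\ref{lem:thick}, $g_t\simeq\theta\circ t_F$.
\end{proof}

\section{Background on algebraic and Real cobordism}\label{sec:background}

\subsection*{Algebraic cobordism}

Let $\Omega_*$ be the algebraic cobordism of Levine and Morel \cite{LM}. For a projective variety $Y$, the group $\Omega_d(Y)$ is generated by morphisms from smooth projective varieties of dimension $d$. The ring $\Omega_*(\Spec\RR)$ is the Lazard ring $\LL=MU_*$, and
\begin{equation}\label{eq:chow}
\Omega_*(Y)/\LL_{>0}\Omega_*(Y)=\CH_*(Y).
\end{equation}
For smooth $Y$ we have $\Omega^j(Y)\cong\MGL^{2j,j}(Y)$ \cite{Le,Ho}. By duality, the source of \eqref{eq:real} is $\Omega^p(X\times W)=\Omega_n(X\times W)$, and
\begin{equation}\label{eq:dual}
\MR(B;W)\cong\MUR^{2p,p}(B\times W(\CC)).
\end{equation}
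Here $S^{i,j}=S^{(i-j)+j\sigma}$, as in \cite{BS}. Realization preserves Thom classes, and hence Gysin maps. So if $Y$ is as in Example~\ref{ex:pres}(2), then \eqref{eq:real} sends $[Y\to X\times W]$ to the class described there.

The kernel of the map from cobordism correspondences to Chow correspondences is nilpotent. Idempotents and isomorphisms of Chow motives therefore lift to cobordism motives \cite[\S2]{VY}.

\subsection*{The coefficients of Real cobordism}

This subsection is used only for flag varieties. For a $C_2$-spectrum $E$ put
$$ \Pi_dE:=\bigoplus_w\pi^{C_2}_{2w+d,w}E_{(2)},\qquad\Pi_d:=\Pi_d\MUR. $$
The kernel of restriction from $\Pi_dE$ to the underlying homotopy groups is $a\,\Pi_{d-1}E$, where $a\in\pi^{C_2}_{-1,-1}$ is the Euler class of $\sigma$.

By Hu and Kriz \cite[Thm.~4.11]{HK}, we have $\Pi_0=\LL_{(2)}$. The ring $\Pi_*$ is generated over $\Pi_0$ by $a\in\Pi_1$ and by classes
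$$ v_ju^{2^{j+1}l}\in\Pi_{2^{j+2}l}\qquad(j\ge0,\ l\in\ZZ). $$
These restrict to $v_j$, where $v_0=2$, and are killed by $a^{2^{j+1}-1}$.

\begin{lem}\label{lem:HK}
Let $m\ge2$. Then $\Pi_{-1}=\Pi_{-2^m-1}=0$, and $\Pi_{-2^m}$ restricts into the ideal $(v_0,\dots,v_{m-2})$.
\end{lem}

\begin{proof}
Consider a nonzero monomial in $\Pi_d$ with $d<0$. Let $j$ be the least index of a factor $v_ju^{2^{j+1}l}$, and let $i$ be the exponent of $a$. Then $d\equiv i\bmod 2^{j+2}$ and $0\le i\le2^{j+1}-2$. This is impossible for $d=-1$ and for $d=-2^m-1$. If $d=-2^m$ and the monomial has nonzero restriction, then $i=0$, and so $j\le m-2$.
\end{proof}

\section{Algebraic classes and regular covers}\label{sec:regular}

\subsection*{A moving lemma}

\begin{prop}\label{prop:moving}
The group $\Omega_n(X\times W)$ is generated by classes $[Y\to X\times W]$ with $Y$ smooth of dimension $n$ and finite over $X$.
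\end{prop}

\begin{proof}
For a connected smooth projective variety $P$ over $X\times W$, define its excess by
$$ e(P):=\max_{x\in X(\CC)}\dim P_x-(\dim P-n)\ \geq0. $$
Let $\mathcal B_e\subseteq\CH_*(X\times W)$ be generated by the pushforwards of products of divisor classes from varieties of excess at most $e$. By resolution of singularities, the $\mathcal B_e$ exhaust the Chow group.

We claim that $\mathcal B_e=\mathcal B_{e-1}$ for $e\ge1$. Given $P$ and finitely many line bundles on it, embed $P$ with codimension $c\geq1$ in
$$ P_0=X\times W\times\PP^{r_1}\times\dots\times\PP^{r_q} $$
in such a way that the line bundles extend to $P_0$. Let $P'$ be the blow-up of $P_0$ along $P$, with exceptional divisor $E$. The class $(-1)^{c-1}E^c$ pushes forward to $[P]$. So a product of divisors on $P$ has the same pushforward, up to sign, as a product of divisors on $P'$. The fiber $P'_x$ is the union of an open subset of $(P_0)_x$ and a $\PP^{c-1}$-bundle over $P_x$. Since $\dim P'=\dim P+c$, we get $e(P')\le\max(0,e(P)-1)$. This proves the claim.

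Now consider the subgroup of $\Omega_*(X\times W)$ generated by pushforwards of products of first Chern classes from varieties of excess zero. It is an $\LL$-submodule, and we have just shown that it surjects onto the Chow group. By \eqref{eq:chow} and induction on the degree, it is the whole group.

It remains to treat a class $c_1(L_1)\cdots c_1(L_m)$ on a variety $P$ of dimension $n+m$, all of whose fibers over $X$ have dimension at most $m$. Let $H$ be ample on $P$. The class $c_1(L\otimes H^k)$ is the power series $\exp(\log x+k\log y)\in\LL[[x,y]]$ evaluated at $c_1(L)$ and $c_1(H)$. The coefficient of $x^iy^j$ is a polynomial in $k$ of degree at most $j$. Hence for $d>\dim P$,
$$ \sum_{k=0}^d(-1)^k\binom dk c_1(L\otimes H^k)=0. $$
Taking $H$ sufficiently ample, we may therefore assume that each $L_i$ is very ample and that its sections interpolate at any $n+1$ points. The zero locus $Y$ of a general section of $\bigoplus L_i$ is smooth and represents the class. By Lemma~\ref{lem:gen}, applied to the fibers $P_x$ with $\ell=n+1$, it is finite over $X$.
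\end{proof}

\subsection*{Complements}

\begin{prop}\label{prop:compl}
Let $Y\to X\times W$ be as in Example~\ref{ex:pres}(2). There is a regular cover $Y'$ of $K$ such that $Y\sqcup Y'$ is homotopic to a constant cover.
\end{prop}

\begin{proof}
Restrict to an affine $U\supseteq K$, and keep the name $Y$. Embed $Y$ in $U\times\AF^r$ with normal bundle $\nu$. Since $Y$ is affine, $\nu$ is the pullback of the tautological bundle $E_1$ along a morphism to a Grassmannian $\Gr$. Let $H_1$ be ample on $W\times\Gr$. Choose a morphism $Y\to\PP^q$ that pulls $\cO(1)$ back to the inverse of $H_1|_Y$. Put
$$ T'=W\times\Gr\times\PP^q,\qquad T=T'\times\PP^r,\qquad H=H_1\boxtimes\cO(1)\boxtimes\cO(1). $$
Then $Y$ is closed in $U\times T$, and $H$ is ample on $T$ and trivial on $Y$. For every $k$, the bundle
$$ E=(T_{T'}\oplus E_1)\otimes H^k $$
has rank $\dim T$, and its restriction to $Y$ is isomorphic to the normal bundle of $Y$ in $U\times T$.

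Such an isomorphism is a section $j$ of $E$ on the first infinitesimal neighborhood $Y^{(2)}$ of $Y$, vanishing on $Y$. The scheme $Y^{(2)}$ is finite and flat over $U$, say of degree $d$. Take $k$ so large that $\Gamma=H^0(T,E)$ surjects, over $\CC$, onto the sections on every finite subscheme of length at most $d+n+2$.

The pairs $(x,s)\in U\times\Gamma$ with $s|_{Y^{(2)}_x}=j_x$ form an affine bundle over $U$. It is a vector bundle, since $U$ is affine. By Lemma~\ref{lem:gen}, applied to $T\setminus Y_x$, the pairs for which $s$ has infinitely many zeros have codimension at least $n+2$. A general section $x\mapsto s_x$ avoids them. Its zero scheme in $U\times T$ is then finite and flat over $U$ with lci fibers. By the choice of $j$, it has the form $Y\sqcup Y'$.

This cover is pulled back from the space of all real sections in $\Gamma$ with finite zero scheme. By Lemma~\ref{lem:gen} again, that space is the complement of an algebraic set of codimension at least $n+2$, so it is $n$-connected. Since $\dim K\le n$, the cover is homotopic to a constant one.
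\end{proof}

\section{The approximation theorem}\label{sec:main}

\emph{Throughout this section $W$ is retract rational.}

\subsection*{Approximating covers}

\begin{prop}\label{prop:spray}
Let $r\geq 1$. A continuous map $K\to H_{N,r}(\RR)$ that is homotopic to a regular map is a uniform limit of regular maps.
\end{prop}

\begin{proof}
We first show that $H=H_{N,r}$ is retract rational. Let $W'\subseteq W\times\AF^r$ be a dense open set that is a retract of an open set $W''\subseteq\AF^M$. Then $H$ is birational to $\Sym^NW'$, which is a retract of $\Sym^NW''$. Choose a linear form on $\AF^M$ that is not constant on $W'$. The configurations in $W''$ on which it takes $N$ distinct values form an open subset of $\AF^{NM}$, by Lagrange interpolation. This open set meets $\Sym^NW'$, which proves the claim.

Banecki proved that a smooth retract rational real variety has a dominating spray (\cite{Ban3} and \cite[Thm.~2.11]{Ban2}; see also \cite[Lem.~2.2]{BK2}). This is a regular map
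$$ \Phi\colon H(\RR)\times\RR^q\to H(\RR) $$
such that $\Phi(h,0)=h$ and $\Phi(h,-)$ is a submersion at $0$.

The rest is the standard spray argument. Fix a compact neighborhood $C$ of the image of the homotopy. There is $\epsilon>0$ such that any map $\epsilon$-close to a map $g\colon K\to C$ has the form $\Phi(g,v)$, with $v\colon K\to\RR^q$ continuous. If $g$ is regular, then $\Phi(g,v)$ is a limit of regular maps, by the Weierstrass theorem applied to $v$. Now divide the homotopy into steps of size less than $\epsilon/2$ and induct.
\end{proof}

\subsection*{Removing the other sheets}

Choose an affine open set $W_1\subseteq W$ containing $W(\RR)$, and a closed embedding $W_1\subseteq\AF^M$. Retract rationality gives a rational map $\psi\colon\AF^M\dashrightarrow W_1$ that is defined at the generic point of $W_1$ and restricts to the identity. Write
$$ \psi(z)=z+e(z)/g(z), $$
where $e$ is a vector of polynomials that vanish on $W_1$, and $g$ is a polynomial that does not vanish identically on $W_1$. Let $W_0=W_1\cap\{g\ne0\}$.

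\begin{prop}\label{prop:descent}
Let $Y\to U$, $\phi\colon Y\to W$ be a regular cover of $K$. Let $\sigma\colon K\to Y(\RR)$ be a continuous section along which $Y\to U$ is \'etale. Suppose that $\phi$ sends every other complex point of $Y$ over $K$ into $W_0$. Then $\phi\circ\sigma$ is approximable.
\end{prop}

\begin{proof}
Take $U$ affine. Let $A$ be the localization of $\cO(U)$ at the functions without zeros on $K$. Its maximal ideals are the points of $K$, and its image in $C(K,\RR)$ is dense. Let $B=\cO(Y)\otimes_{\cO(U)}A$, a finite projective $A$-algebra. Every closed point of $\Spec B$ maps into $W_1$, so we may regard $\phi$ as an element of $B^M$. Put $h=g(\phi)\in B$, and consider
$$ \mu\colon A\oplus B\to B,\qquad(\alpha,b)\mapsto\alpha+h^2b. $$

The fiber of $B$ at $x\in K$ is $\RR\times B''$, where the first factor corresponds to $\sigma(x)$ and $h$ is a unit in $B''$. So $\mu$ is surjective on this fiber, and $(\alpha,b)\mapsto b(\sigma(x))$ maps its kernel there isomorphically onto $\RR$. It follows that $\mu$ is split surjective. It also follows that the functions $b\circ\sigma$, for $(\alpha,b)\in\ker\mu$, have no common zero on $K$. They form an $A$-module, so they are dense in $C(K,\RR)$.

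We can therefore write
$$ \phi=\alpha+h^2b,\qquad\alpha\in A^M,\quad b\in B^M, $$
with $b\circ\sigma$ as small as we please. Since $e(\phi)=0$, Taylor expansion at $\phi$ gives
$$ g(\alpha)=h(1-hb_1),\qquad e(\alpha)=h^2b_2. $$
Here $b_1$ and $b_2$ are fixed polynomials in $(\phi,b)$ that vanish for $b=0$. They are thus small along $\sigma$, and $1-hb_1$ is a unit in each $\cO_{Y,\sigma(x)}$.

If $g(\alpha)=0$ in $A$, then $h=0$ and $\alpha=\phi$ in these local rings, so $\phi\circ\sigma$ is already regular. Otherwise $\psi(\alpha)$ is a rational map $X\dashrightarrow W_1$. The element $g(\alpha)$ divides $e(\alpha)$ in $\cO_{Y,\sigma(x)}$. By faithful flatness it does so in $\cO_{X,x}$. Hence $\psi(\alpha)$ is regular on $K$, where it equals
$$ \Bigl(\phi-h^2b+\frac{hb_2}{1-hb_1}\Bigr)\circ\sigma. $$
This is arbitrarily close to $\phi\circ\sigma$.
\end{proof}

\subsection*{The main theorem}

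\begin{thm}\label{thm:main}
For a continuous map $f\colon K\to W(\RR)$, the following are equivalent:
\begin{enumerate}
\item $f$ is approximable;
\item $f$ is homotopic to a regular map;
\item $[f]\in\MR(K;W)$ is algebraic.
\end{enumerate}
\end{thm}

\begin{proof}
Nearby maps are homotopic, so (1) implies (2).

Let $U\to W$ be a morphism on a Zariski neighborhood of $K$. Resolve the closure of its graph by a morphism $Y\to X\times W$ such that $Y\to X$ is an isomorphism over $U$. Then \eqref{eq:real} sends $[Y]$ to the class of the given map. So (2) implies (3).

Assume (3). By Proposition~\ref{prop:moving}, we have $[f]+[Y_-]=[Y_+]$ in $\MR(K;W)$, where $Y_\pm$ are smooth and finite over $X$. By Example~\ref{ex:pres} and Theorem~\ref{thm:top}, there is a constant cover $c$ with
$$ f\sqcup Y_-\sqcup c\simeq Y_+\sqcup c. $$
Add to both sides a complement $Y'$ of $Y_-$, as in Proposition~\ref{prop:compl}. We obtain a constant cover $c'$ with
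$$ f\sqcup c'\simeq Y_+\sqcup Y'\sqcup c, $$
and the right side is regular. Moving $c'$ in its component of $\cM$, we may assume that it is a reduced subscheme of $W_0\times(\AF^r\setminus0)$.

For large $r$, the map
$$ K\to H_{N,r}(\RR),\qquad x\mapsto\{(f(x),0)\}\cup c' $$
is thus homotopic to a regular map. By Proposition~\ref{prop:spray} it is a limit of regular maps. A close approximation is a regular cover $(Y,\phi)$ whose fiber over $x$ consists of one reduced real point $\sigma(x)$ near $(f(x),0)$, together with a subscheme near $c'$. The latter maps into $W_0$. By Proposition~\ref{prop:descent}, the map $\phi\circ\sigma$ is approximable. It is arbitrarily close to $f$, so (1) holds.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection*{Targets with Tate motive}

\begin{thm}\label{thm:tate}
Suppose that $W$ is retract rational, that its integral Chow motive is a sum of Tate motives, and that $\CH^*(W)$ is generated by divisors. Then $f$ is approximable if and only if
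$$ f^*w_1(L(\RR))\in H^1_{\mathrm{alg}}(K;\FF_2) $$
for every line bundle $L$ on $W$.
\end{thm}

\begin{proof}
The condition is necessary, because line bundles on open subsets of $X$ extend to $X$.

Conversely, the decomposition of the motive lifts to cobordism. So there are classes $e_i\in\Omega^*(W)$ that split $\MGL\wedge W_+$ into a sum of modules $\Sigma^{2j,j}\MGL$. The class $[f]$ is then algebraic if and only if each $f^*e_i$ lies in the image of the $\LL$-algebra map $\Omega^*(X)\to\MUR^{2*,*}(K)$. By \eqref{eq:chow}, the $\LL$-algebra $\Omega^*(W)$ is generated by classes $c_1(L)$. The Real line bundle $f^*L(\CC)$ is the complexification of $f^*L(\RR)$. By hypothesis it is the restriction of a line bundle on $X$, so $f^*c_1(L)$ lies in the image.
\end{proof}

\begin{exm}\label{ex:surfaces}
The theorem applies to blow-ups of $\PP^p$ at real points, and to the moduli spaces $\overline M_{0,m}$ \cite{Ke}. Let $W$ be a rational surface with nonorientable real locus. By \cite{BH}, $W(\RR)$ is biregularly isomorphic to the real locus of a blow-up of $\PP^2$ at real points. On such a blow-up every class in $H^1(-;\FF_2)$ is algebraic. So $f$ is approximable if and only if $f^*H^1(W(\RR);\FF_2)\subseteq H^1_{\mathrm{alg}}(K;\FF_2)$.
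\end{exm}

\subsection*{Rost motives}

Call a smooth projective real variety $Y$ \emph{even} if
$$ \Omega^*(Y)\to\MUR^{2*,*}(Y(\CC))\ \text{ is onto}\qquad\text{and}\qquad\MUR^{2*+1,*}(Y(\CC))=0. $$
Correspondences act on these groups, so the definition extends to cobordism motives. Evenness is preserved by sums and Tate twists. Both $\Spec\RR$ and $\Spec\CC$ are even, the first by \cite{HK} and the second because $MU_*=\LL$.

Fix $m\ge2$, put $k=2^{m-1}-1$, and let $Q$ be the quadric $x_0^2+\dots+x_{k+1}^2=0$. Rost \cite{Ro} constructed a summand $R_m$ of the Chow motive of $Q$ which over $\CC$ consists of the classes of codimension $0$ and $k$. Lift its projector to an idempotent $\pi\in\Omega^k(Q\times Q)$. The algebraic cobordism of this motive was computed by Vishik and Yagita \cite{VY}. We compare it with its realization.

\begin{lem}\label{lem:rost}
The motive $R_m$ is even after localization at $2$.
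\end{lem}

\begin{proof}
Let $\cF$ be the summand of $F(Q(\CC)_+,\MUR)$ cut out by $\pi$. Its underlying $MU$-module is free on $\pi(1)$ and the class $\pt$ of a point.

The space $Q(\CC)$ is a free $C_2$-complex of dimension $2k$. So there is an equivariant map to the sphere $S((2k+1)\sigma)$. The quotient $Q(\CC)/C_2$ is $\Gr_2(\RR^{k+2})$, and the degree of the map is congruent mod $2$ to $w_1^{2k}[\Gr_2(\RR^{k+2})]$. This is the reduction of the Catalan number $\frac1{k+1}\binom{2k}k$, which is odd because $k+1$ is a power of $2$. Hence the induced map
$$ \MUR\wedge C(a^{2^m-1})\simeq F(S((2k+1)\sigma)_+,\MUR)\to\cF $$
is a $2$-local equivalence of underlying spectra. Both sides have trivial geometric fixed points, so it is a $2$-local equivalence. We obtain exact sequences
$$ \Pi_d\to\Pi_d\cF\to\Pi_{d-2^m}. $$
By Lemma~\ref{lem:HK}, $\Pi_{-1}\cF=0$. So restriction is injective on $\Pi_0\cF$, and by the same lemma its image lies in
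\begin{equation}\label{eq:image}
\LL_{(2)}\cdot\pi(1)\ \oplus\ (v_0,\dots,v_{m-2})\cdot\pt.
\end{equation}

It remains to show that algebraic classes fill the second summand. Let $\pi^t$ be the transpose of $\pi$. The class $\epsilon=\pi^t(1)\in\Omega^0(Q)$ maps to $1\in\CH^0(Q)$, so it is a unit. For $j\le m-2$, let $Q_j\subset Q$ be a smooth linear section of dimension $2^j-1$, and put $z_j=\epsilon^{-1}[Q_j\to Q]$. Over $\CC$ we have $\pi^t(\pt)=\pt$, and so
$$ \int_Q\pi(z_j)\cdot\pt=\int_Qz_j\cdot\pt=0,\qquad\int_Q\pi(z_j)=\int_Qz_j\epsilon=[Q_j]. $$
Thus $\pi(z_j)$ restricts to $[Q_j]\cdot\pt$. In particular $[Q_j]$ lies in the ideal in \eqref{eq:image}.

We have $[Q_0]=2$. For $d=2^j-1\geq1$, the characteristic number $s_d(Q_j)=2(d+2-2^d)$ is not divisible by $4$. Since $s_d$ takes even values in this dimension and vanishes on decomposables, $[Q_j]$ is a unit multiple of $v_j$ modulo $(v_0,\dots,v_{j-1})$. So the $[Q_j]$ generate the ideal.
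\end{proof}

\subsection*{Flag varieties}

\begin{prop}\label{prop:even}
Let $G$ be a semisimple real group whose anisotropic kernel has only factors of classical type. Every flag variety $Y$ of $G$ is even.
\end{prop}

\begin{proof}
The variety $Y_\CC$ is cellular, and restriction followed by transfer is multiplication by $2$ in $\MUR$-cohomology. So the two groups that obstruct evenness are killed by $2$, and we may tensor with $\ZZ_2$.

Recall that the level $s$ of a field $F\supseteq\RR$ is the least number of squares with sum $-1$. If it is finite, it is a power of $2$, the form $s\langle1\rangle$ is anisotropic, and $2s\langle1\rangle$ is hyperbolic \cite[Ch.~XI]{La}. So the level determines the Witt index of every sum of squares. It therefore determines the Tits indices over $F$ of the compact groups $SO(q)$, $SU(q)$ and $Sp(q)$. For the last two, the group is split if $s=1$, respectively $s\le2$. Otherwise the Witt index of the Hermitian form is read from its trace form $2q\langle1\rangle$, respectively $4q\langle1\rangle$. The Tits index of $G_F$ is determined by that of the real anisotropic kernel over $F$ \cite{Ti}. Hence the existence of an $F$-point on a flag variety $Y'$ of $G$ depends only on the level of $F$.

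Suppose that $Y'$ has no real point. Then $\RR(Y')$ has level $2^{m-1}$ for some $m\ge2$. The function field of the quadric $Q$ above has the same level \cite[Ch.~XI]{La}. So there are rational maps in both directions between $Y'$ and $Q$. Their upper motives with $\FF_2$-coefficients are therefore isomorphic \cite[\S2]{Ka2}, and that of $Q$ is $R_m$.

By Karpenko's theorem \cite[Thm.~1.1]{Ka1}, the Chow motive of $Y$ with $\FF_2$-coefficients is a sum of twists of upper motives of flag varieties of $G$, and of flag varieties of $G_\CC$ regarded over $\RR$. It is thus a sum of twists of $\Spec\RR$, of $\Spec\CC$, and of motives $R_m$.

This isomorphism lifts to $\ZZ_2$-coefficients. Indeed, the endomorphism rings involved are extensions of finitely generated free $\ZZ_2$-modules by groups killed by $2$, so they are $2$-adically complete. It then lifts to cobordism, and Lemma~\ref{lem:rost} finishes the proof.
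\end{proof}

Suppose that a flag variety has a real point. Then it is rational, by the Bruhat decomposition. The compact factors of the group act trivially on it, and we may discard them. The anisotropic kernel of a noncompact simple real group has only classical factors \cite{Ti}. So Proposition~\ref{prop:even} applies to all products of flag varieties with real points and flag varieties of compact classical groups.

\begin{thm}\label{thm:oka}
Let $X$ and $W$ be flag varieties with real points. Then $f\colon K\to W(\RR)$ is approximable if and only if $[f]$ extends to $\MR(X(\CC);W)$.
\end{thm}

\begin{proof}
The variety $X\times W$ is even. By \eqref{eq:dual}, the first map in \eqref{eq:real} is onto. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{thm}\label{thm:rankone}
Let $W$ be a flag variety with a real point, and let $q\ge1$. Every continuous map from $S^q$, $\RR P^q$, $\CC P^q$ or $\HH P^q$ to $W(\RR)$ is approximable.
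\end{thm}

\begin{proof}
For $S^q$, let $X$ be the quadric $x_0^2+\dots+x_q^2=y^2$, and let $D$ be the divisor $y=0$. For $\FF P^q$ with $\FF=\RR,\CC,\HH$, let $X$ be the real variety of $\FF$-lines in $\FF^{q+1}$, and let $D$ be the divisor of lines isotropic for the standard Hermitian form. In each case $X$ is a flag variety, and $D$ is either $\Spec\CC$ or a flag variety of a compact classical group. So $D\times W$ is even.

The complement $(X\setminus D)(\CC)$ is the complexification of the compact symmetric space $X(\RR)$. It is diffeomorphic to the tangent bundle of $X(\RR)$, with conjugation acting by $-1$ on the fibers. So it retracts equivariantly onto $X(\RR)$. By \eqref{eq:dual}, the Gysin sequence reads
$$ \MR(X(\CC);W)\to\MR(X(\RR);W)\to\MUR^{2p-1,p-1}((D\times W)(\CC))=0. $$
Every class extends, and Theorem~\ref{thm:oka} applies.
\end{proof}

The graph of an isometric embedding $\FF^j\to\FF^m$ is a maximal isotropic subspace for the Hermitian form of signature $(j,m)$. This identifies the Stiefel manifolds, and the groups $SO(m)$, $U(m)$ and $Sp(m)$, with real flag manifolds. The adjoint orbits of a compact connected group are the real loci of the Weil restrictions of its complex flag varieties. Theorem~\ref{thm:rankone} thus covers all the targets listed in the introduction.

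\end{document}
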